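# Kirchhoff damping and the sharp threshold for the strong Navier–Stokes–Fourier limit of the Boltzmann equation in a bounded domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study renormalized solutions of the Boltzmann equation with Knudsen number $\varepsilon$ and Maxwell accommodation coefficient $\alpha$. Jiang and Masmoudi proved strong convergence to the incompressible limit for $\alpha=\mathrm{const}\cdot\sqrt\varepsilon$. We prove that strong convergence holds for all data with relative entropy $O(\varepsilon^2)$ if and only if $\alpha/\varepsilon\to\infty$. This includes diffuse reflection. We also determine the evolution of each acoustic mode, uniformly in time and in $\alpha\in[\varepsilon,1]$. Its lifetime is of order $\sqrt\varepsilon+\varepsilon/\alpha$, and its damping rate is explicit.

## 1. Setting and results

### 1.1 Setting

Let $\Omega\subset\mathbb R^D$, $D\ge2$, be bounded, connected and smooth, with outer normal $n$. Let $M=(2\pi)^{-D/2}e^{-|v|^2/2}$, $\sigma=1+|v|^2$ and $\langle h\rangle=\int hM\,dv$. On $\Sigma_\pm=\{(x,v):x\in\partial\Omega,\ \pm v\cdot n>0\}$ we use the measure $d\varsigma=|v\cdot n|M\,dv\,dS$. Put
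$$Rv=v-2(v\cdot n)n,\qquad \bar h=\sqrt{2\pi}\,\langle h\,(v\cdot n)_+\rangle .$$
The relative density $G=1+\varepsilon g_\varepsilon$ solves
$$\varepsilon\partial_tG+v\cdot\nabla G=\frac1\varepsilon\iint(G'G_1'-GG_1)\,b\,d\omega\,M_1dv_1,$$
$$\gamma_-G=(1-\alpha)\,\gamma_+G\circ R+\alpha m,\qquad m=\overline{\gamma_+G}.$$

We normalize $d\mu=b\,d\omega\,M_1dv_1\,Mdv$ to have mass one and denote its integral by $\langle\!\langle\cdot\rangle\!\rangle$. Put $b_0=\int b\,d\omega$ and $a(v)=\int b_0(v_1-v)M_1dv_1$. The norm of $L^p(aM\,dv)$ is written $\|\cdot\|_p$.

The kernel $b$ is positive, has the usual symmetries, and satisfies the following assumptions of [LM, JM]. They cover cutoff hard and soft potentials.

* **(K1)** The DiPerna–Lions growth condition holds. In particular $a\le C\sigma$ and $a=o(|v|^2)$.
* **(K2)** $a\ge C^{-1}\sigma^{-k}$ for some $k$.
* **(K3)** For some $s>1$, $b_0(v_1-v)/(aa_1)$ is bounded in $L^s(a_1M_1dv_1)$, uniformly in $v$.
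* **(K4)** The operator $h\mapsto a^{-1}\iint(h'+h_1')b\,d\omega M_1dv_1$ is compact on $L^2(aM)$.

Write $[h]=h'+h_1'-h-h_1$ and $Lh=-\iint[h]\,b\,d\omega M_1dv_1$. Let $P$ be the $L^2(M)$ projection onto $\mathcal N=\ker L=\operatorname{span}\{1,v,|v|^2\}$, and $P^\perp=1-P$. We use two standard consequences of the assumptions ([LM], [JM, §2.2]).

* The operator $\mathcal Kh=a^{-1}\iint(h_1+h'+h_1')b\,d\omega M_1dv_1$ is bounded on every $L^p(aM)$ and compact on $L^2(aM)$.
* $a^{-1}L$ is Fredholm on $L^p(aM)$ for $1<p<\infty$. Thus $\inf_{h_0\in\mathcal N}\|h-h_0\|_2^2\le C\langle\!\langle[h]^2\rangle\!\rangle$. For $\xi\perp\mathcal N$, the solution $\hat\xi\perp\mathcal N$ of $L\hat\xi=\xi$ satisfies $\|\hat\xi\|_p\le C_p\|\xi/a\|_p$.

Set
$$\eta=\tfrac12(|v|^2-D-2),\qquad A=v\otimes v-\tfrac{|v|^2}DI,\qquad B=\eta v,\qquad c^2=\tfrac{D+2}D.$$
By isotropy, $\hat A$ is even and $\hat B$ is odd. The viscosity $\nu>0$ and the thermal diffusivity $\kappa>0$ are defined by
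$$\langle A_{ij}\hat A_{kl}\rangle=\nu\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac2D\delta_{ij}\delta_{kl}\big),\qquad \langle B_i\hat B_j\rangle=\tfrac{D+2}2\kappa\,\delta_{ij}.\tag{1.1}$$

A *solution* means a DiPerna–Lions–Mischler solution ([M], [JM, Proposition 2.1]). Thus $0\le G\in C([0,\infty);L^1(M\,dv\,dx))$, and the boundary condition holds almost everywhere. For $\Gamma\in C^1$ with $\Gamma'$ compactly supported, the renormalized equation for $\Gamma(G)$ holds, together with Green's formula. Finally, with $H(G)=\int_\Omega\langle G\log G-G+1\rangle dx$,
$$\begin{aligned}H(G(t))&+\frac1{4\varepsilon^2}\int_0^t\!\!\int_\Omega\Big\langle\!\!\Big\langle(G'G_1'-GG_1)\log\frac{G'G_1'}{GG_1}\Big\rangle\!\!\Big\rangle\\&+\frac\alpha\varepsilon\int_0^t\!\!\int_{\Sigma_+}\Big(G\log\frac Gm-G+m\Big)d\varsigma\le H(G^{in}).\end{aligned}\tag{1.2}$$
Throughout, we assume only that
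$$H(G^{in})\le C^{in}\varepsilon^2,\qquad \int_\Omega\langle g^{in}_\varepsilon\rangle dx=0,\tag{1.3}$$
where $C^{in}$ is arbitrary.

Fix $\beta\in C^2([0,\infty))$ with $0\le\beta'\le1$, with $\beta(z)=z-1$ for $z\le3/2$, and constant for $z\ge2$. The *truncated fluctuation* is
$$f=f_\varepsilon=\beta(G)/\varepsilon .$$
It satisfies $|f|\le1/\varepsilon$ and equals $g_\varepsilon$ where $G\le3/2$.

### 1.2 Previous results

The weak Navier–Stokes limit for renormalized solutions, in the program of Bardos, Golse and Levermore [BGL], is due to Golse and Saint-Raymond [GS2] and to Levermore and Masmoudi [LM]. Maxwell walls were treated in [MS, S, JM].

The best previous strong convergence result that I know in this class is that of Jiang and Masmoudi [JM, Theorem 3.1]. It requires $\alpha=\sqrt{2\pi}\chi\sqrt\varepsilon$ with $\chi>0$ fixed. They adapt the acoustic damping mechanism of Desjardins, Grenier, Lions and Masmoudi [DGLM]. They announce the other powers $\alpha=\varepsilon^s$, $0\le s<1$, without proof.

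Guo, Jung and Zhou [GJZ] record that the strong limit had remained open except for $\alpha\sim\sqrt\varepsilon$. They prove it for all $\alpha\in[0,1]$ within a perturbative framework of strong solutions. That framework does not cover renormalized solutions with general data (1.3).

### 1.3 New results

Write $\Omega_T=(0,T)\times\Omega$, and let $\theta_\Omega(t)$ be the mean of $\theta$ over $\Omega$.

**Theorem 1 (strong limit in the whole Dirichlet regime).** *Let $\varepsilon\to0$ along a sequence, with $\alpha_\varepsilon\in(0,1]$ and $\alpha_\varepsilon/\varepsilon\to\infty$. Suppose that $\langle(1,v,|v|^2/D-1)g_\varepsilon^{in}\rangle\to(\rho^{in},u^{in},\theta^{in})$ in distributions. Every subsequence has a further subsequence along which the following hold for all $T$.*

*(a) For every $p<\infty$,*
$$g_\varepsilon\to g=\theta_\Omega+u\cdot v+\theta\eta\quad\text{strongly in }L^p\big(0,T;L^1(\sigma M\,dv\,dx)\big).$$
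*Moreover $f_\varepsilon\to g$ strongly in $L^2(\Omega_T;L^2(M))$.*

*(b) The pair $(u,\theta)\in C_w([0,T];L^2)\cap L^2(0,T;H^1_0)$ is a weak solution of*
$$\operatorname{div}u=0,\qquad \partial_tu+u\cdot\nabla u+\nabla\Pi=\nu\Delta u,\qquad \partial_t\big(\theta-\tfrac2{D+2}\theta_\Omega\big)+u\cdot\nabla\theta=\kappa\Delta\theta .$$
*At $t=0$, $u$ is the Leray projection of $u^{in}$, and $\theta-\frac2{D+2}\theta_\Omega=\frac D{D+2}\theta^{in}-\frac2{D+2}\rho^{in}$.*

*(c) Weakly in $L^1(\Omega_T;L^1(\sigma M))$,*
$$\varepsilon^{-1}P^\perp f_\varepsilon\rightharpoonup\tfrac12P^\perp(g^2)-\hat A:\nabla u-\hat B\cdot\nabla\theta .$$
*Also $\varepsilon^{-1}(g_\varepsilon-f_\varepsilon)\to0$ in $L^1(\Omega_T;L^1((1+|v|)^sM))$ for every $s<2$.*

Besides the range of $\alpha$, this statement differs from [JM, Theorem 3.1] in two ways.

First, the term $\theta_\Omega$ is absent there, but it is necessary. The density fluctuation $\rho=\langle g\rangle$ has mean zero and $\nabla(\rho+\theta)=0$, so $\rho+\theta=\theta_\Omega$. This need not vanish: by (b), $\theta_\Omega(0)$ is the mean of $\theta^{in}$. Bella, Feireisl and Oschmann [BFO] found the analogous nonlocal term for compressible fluids.

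Second, [JM] state the Chapman–Enskog correction for $g_\varepsilon$, although their argument treats a truncated fluctuation. We keep the truncation explicit and do not claim the endpoint $s=2$ in (c).

To state the other results, fix $\lambda>0$ such that the complex space
$$E_\lambda=\{\psi:\ -c^2\Delta\psi=\lambda^2\psi\text{ in }\Omega,\ \partial_n\psi=0\text{ on }\partial\Omega\}$$
is nontrivial. The amplitude of the acoustic mode $\psi\in E_\lambda$ is
$$\mathfrak a_\varepsilon(t;\psi)=\int_\Omega\langle g_\varepsilon(t)Y_\psi\rangle dx,\qquad Y_\psi=\frac{|v|^2}{D+2}\psi+\frac{v\cdot\nabla\psi}{i\lambda}.$$

**Theorem 2 (sharpness).** *Suppose that $\alpha_\varepsilon/\varepsilon$ is bounded and that $\liminf|\mathfrak a_\varepsilon(0;\psi)|>0$ for some mode $\psi$. Then, for every $T>0$, no subsequence of $g_\varepsilon$ converges strongly in $L^1(\Omega_T;L^1(\sigma M))$.*

The data $G^{in}=1+\varepsilon\psi$, with $\psi\ne0$ real, satisfy the hypothesis. So strong compactness holds for all data (1.3) **if and only if** $\alpha_\varepsilon/\varepsilon\to\infty$.

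Now put $\tau=\sqrt\varepsilon+\varepsilon/\alpha$, and define $z_u,z_\theta$ by
$$\frac1{z_u}=\frac{\sqrt{2\pi}\,\varepsilon}\alpha+e^{-i\pi/4}\sqrt{\frac\varepsilon{\lambda\nu}},\qquad \frac1{z_\theta}=\frac{D+2}{D+1}\,\frac{\sqrt{2\pi}\,\varepsilon}\alpha+e^{-i\pi/4}\sqrt{\frac\varepsilon{\lambda\kappa}}.\tag{1.4}$$
Define $\Lambda:E_\lambda\to E_\lambda$ by
$$\int_\Omega(\Lambda\psi)\varphi=\frac{c^2z_u}{2\lambda^2}\int_{\partial\Omega}\nabla\psi\cdot\nabla\varphi+\frac{z_\theta}D\int_{\partial\Omega}\psi\varphi\qquad(\varphi\in E_\lambda).\tag{1.5}$$

**Theorem 3 (damping law).** *There are $C,c_1>0$, depending only on $\Omega,b,\lambda,C^{in}$, such that for all $0<\varepsilon\le\alpha\le1$, all solutions and all $t\ge0$,*
$$\big|\mathfrak a_\varepsilon(t;\psi)-e^{i\lambda t/\varepsilon}\,\mathfrak a_\varepsilon(0;e^{-t\Lambda}\psi)\big|\le C\sqrt\tau\,\|\psi\|_{L^2}.$$
*Moreover $\|\Lambda\|\le C/\tau$ and $\|e^{-t\Lambda}\|\le e^{-c_1t/\tau}$.*

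In particular,
$$\|\mathfrak a_\varepsilon(\cdot\,;\psi)\|_{L^2(0,T)}=O\big(\varepsilon^{1/4}+\sqrt{\varepsilon/\alpha}\big).$$
This rate is optimal when $\tau\to0$ and $|\mathfrak a_\varepsilon(0;\psi)|$ is bounded below, because the amplitude then stays bounded below for a time proportional to $\tau$.

For $\alpha\gg\sqrt\varepsilon$, (1.5) is asymptotic to the classical viscous and thermal wall damping going back to Kirchhoff [K]. For $\varepsilon\ll\alpha\ll\sqrt\varepsilon$, its leading term is proportional to $\alpha/\varepsilon$ and does not depend on the collision kernel.

**Method.** As in [DGLM, JM], we test the equation against an approximate eigenfunction. The new point is that no Knudsen layer equation has to be solved, because the mismatch at the wall is controlled by entropy dissipation (Lemma 8). This makes the argument uniform in $\alpha$. The nonlinear terms in the viscous layer are controlled by a coercivity inequality (Lemma 4) and a non-concentration estimate (Lemma 7).

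## 2. Collision estimates

Assume $\varepsilon\le1$. Unless stated otherwise, constants do not depend on $\varepsilon$ or $\alpha$.

A *weight* is a function $W(v)\ge1$, independent of $\varepsilon$ and $\alpha$, that lies in $L^p(M)$ for all $p<\infty$. By (K1) and (K2), it is equivalent to require this with $aM$ in place of $M$. Polynomials, $a^{\pm1}$, $\hat A$, $\hat B$ and their products are bounded by weights. The weight $W$ may change from line to line.

Define
$$q=\frac{\sqrt{G'G_1'}-\sqrt{GG_1}}{\varepsilon^2},\qquad Q=\langle\!\langle q^2\rangle\!\rangle^{1/2},\qquad \mathsf e=\frac{\langle G\log G-G+1\rangle}{\varepsilon^2},\qquad N=\|f\|_{5/2}^2,$$
$$\delta(t)^2=\int_\Omega Q^2dx+\frac\alpha{\varepsilon^3}\int_{\Sigma_+}(\sqrt G-\sqrt m)^2d\varsigma .$$
We have $(x-y)\log\frac xy\ge4(\sqrt x-\sqrt y)^2$ and $x\log\frac xy-x+y\ge(\sqrt x-\sqrt y)^2$. Hence (1.2) gives
$$\langle f^2\rangle\le C\mathsf e,\qquad\int_\Omega\mathsf e\,dx\le C^{in},\qquad\int_0^\infty\delta^2dt\le C^{in}.\tag{2.1}$$
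By Hölder's inequality, $\langle Wf^2\rangle\le CN$ for each weight.

Let $\mathbf 1_*$ be the indicator of $\{G,G_1,G',G_1'\le3/2\}$, and write $h^\#=|h|+|h_1|+|h'|+|h_1'|$. The renormalized equation is
$$(\varepsilon\partial_t+v\cdot\nabla)f=\iint(\tilde q+r_1+r_2)\,b\,d\omega\,M_1dv_1,\tag{2.2}$$
where
$$\tilde q=\mathbf 1_*\frac{G'G_1'-GG_1}{\varepsilon^2},\qquad r_1=2(1-\mathbf 1_*)\beta'(G)\sqrt{GG_1}\,q,\qquad r_2=(1-\mathbf 1_*)\beta'(G)\varepsilon^2q^2 .$$
The collision symmetries give $\langle\!\langle\tilde q\,\xi\rangle\!\rangle=0$ for $\xi\in\mathcal N$.

Put $\mathfrak n=\tilde q-[f]/\varepsilon$. Where $\mathbf 1_*=1$, we have $\mathfrak n=f'f_1'-ff_1$. Elsewhere $|\mathfrak n|\le4\varepsilon^{-2}$, and one of the four values of $f$ is at least $1/(2\varepsilon)$. Therefore
$$[f]=\varepsilon(\tilde q-\mathfrak n),\qquad|\tilde q|\le3|q|,\qquad|\mathfrak n|\le C(f^2)^\#.\tag{2.3}$$
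Each of the four velocities has law $aM\,dv$ under $\mu$. So, for $\xi\perp\mathcal N$ with $|\xi|\le W$, Hölder's inequality gives
$$\varepsilon^{-1}\langle f\xi\rangle=\langle\!\langle\hat\xi(\mathfrak n-\tilde q)\rangle\!\rangle,\qquad\varepsilon^{-1}|\langle f\xi\rangle|\le C(Q+N).\tag{2.4}$$

**Lemma 4.** *For a unit vector $\mathbf e$, let $\varpi_{\mathbf e}=(v\cdot\mathbf e)^2/\sigma$. Pointwise in $(t,x)$ and uniformly in $\mathbf e$,*
$$N\le C\langle\varpi_{\mathbf e}f^2\rangle+C\varepsilon Q^{3/2}.$$

*Proof.* Put $\varphi=\varepsilon f$, $\varrho=\varepsilon^2Q$ and $y=\|\varphi\|_2$. Recall that $|\varphi|\le1$. We must show
$$\|\varphi\|_{5/2}^2\le C\langle\varpi_{\mathbf e}\varphi^2\rangle+C\varrho^{3/2}.\tag{2.5}$$

First,
$$|\varphi|\le C\big(|\varphi_1|+|\varphi'|+|\varphi_1'|+\varepsilon^2|q|\big).$$
This is trivial if one of the first three terms is at least $1/2$. Otherwise $G_1,G',G_1'\in(1/2,3/2)$. The bound then follows from $\sqrt G=(\sqrt{G'G_1'}-\varepsilon^2q)/\sqrt{G_1}$ and $|\varphi|\le C|\sqrt G-1|$. Averaging in $(v_1,\omega)$ gives
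$$|\varphi|\le C\mathcal K|\varphi|+h,\qquad\|h\|_2\le C\varrho.\tag{2.6}$$

Decompose $\varphi=\varphi_0+\varphi_\perp$ orthogonally in $L^2(aM)$, with $\varphi_0\in\mathcal N$. Then $\|\varphi_0\|_p\le C_py$ for $p<\infty$. Coercivity of $L$ and (2.3) give
$$\|\varphi_\perp\|_2\le C\varrho+C\|\varphi^2\|_2 .$$
For $s>0$, the set $E=\{|\varphi|>s\}$ has $aM$-measure at most $y^2/s^2$. Outside $E$ we have $\varphi^2\le\varphi_0^2+2s|\varphi_\perp|$. On $E$ we use $\varphi^2\le|\varphi|$ and (2.6), and we bound $\mathcal K|\varphi_0|$ in $L^4(aM)$. This yields
$$\|\varphi_\perp\|_2\le C\varrho+Cy^2+Cs^{-1/2}y^{3/2}+C\big(s+\|\mathbf 1_E\mathcal K\|_{2\to2}\big)\|\varphi_\perp\|_2 .$$
Since $\mathcal K$ is compact, $\|\mathbf 1_E\mathcal K\|_{2\to2}$ tends to zero uniformly with the measure of $E$. Fix $s$ small, and then $y_0$ small. For $y\le y_0$ we obtain
$$\|\varphi_\perp\|_2\le C\varrho+Cy^{3/2}.$$

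Equivalence of norms on $\mathcal N$ and rotation invariance give
$$\|\varphi_0\|_{5/2}^2\le C\langle\min(\varpi_{\mathbf e},a)\varphi_0^2\rangle\le C\langle\varpi_{\mathbf e}\varphi^2\rangle+C\|\varphi_\perp\|_2^2 .$$
Also $\|\varphi_\perp\|_{5/2}\le\|\varphi_\perp\|_2^{3/4}\|\varphi_\perp\|_{10}^{1/4}$ and $\|\varphi_\perp\|_{10}\le C$. Hence
$$\|\varphi\|_{5/2}^2\le C\langle\varpi_{\mathbf e}\varphi^2\rangle+C\varrho^{3/2}+Cy^{9/4}.$$
Since $y\le\|\varphi\|_{5/2}$, the last term is absorbed after decreasing $y_0$. This proves (2.5) for $y\le y_0$.

For $y>y_0$, choose $s'>0$ so that $\{\varpi_{\mathbf e}<s'a\}$ has $aM$-measure at most $y_0^2/2$. Then $\langle\varpi_{\mathbf e}\varphi^2\rangle\ge s'y_0^2/2$, while the left side of (2.5) is at most $1$. ∎

Next we bound the large values of $G$. Separating the cases $G\ge e^{|v|^2/40}$ and $G<e^{|v|^2/40}$ gives
$$\sigma G\mathbf 1_{G>3/2}\le C(G\log G-G+1)+Ce^{|v|^2/20}\mathbf 1_{G>3/2}.\tag{2.7}$$
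We have $|g_\varepsilon-f|\le\varepsilon^{-1}G\mathbf 1_{G>3/2}$ and $\mathbf 1_{G>3/2}\le4\varepsilon^2f^2$. Hölder's inequality with exponents $4$ and $4/3$ therefore gives
$$\sup_t\int_\Omega\langle\sigma|g_\varepsilon-f|\rangle dx\le C\sqrt\varepsilon.\tag{2.8}$$

Define
$$J=\varepsilon^{-2}\big(\|\mathbf 1_{G>3/2}\|_{9/8}+\langle aG\mathbf 1_{G>3/2}\rangle\big).$$
Since $e^{|v|^2/20}/a\in L^5(aM)$, (2.7) and Lemma 4 imply
$$J+\varepsilon^{-2}\langle\sigma G\mathbf 1_{G>3/2}\rangle\le C(\mathsf e+N),\qquad\int_\Omega(N+J)\,dx\le C(1+\varepsilon\delta^2).\tag{2.9}$$

The function $\beta'(G)\sqrt G$ is bounded, and
$$(1-\mathbf 1_*)G_1\le\tfrac32(\mathbf 1_{G>3/2})^\#+G_1\mathbf 1_{G_1>3/2}.$$
By (K3), $\int W^2b_0(v_1-v)M\,dv\le Ca(v_1)$. The Cauchy–Schwarz and Hölder inequalities now give
$$\langle\!\langle W|r_1|\rangle\!\rangle\le C\varepsilon QJ^{1/2}.\tag{2.10}$$
We collect the error terms in
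$$\mathcal R(t)=\int_\Omega QJ^{1/2}dx+\sqrt\varepsilon\,\delta^2+\varepsilon\le C(\delta+\sqrt\varepsilon\,\delta^2+\varepsilon).$$
By (2.1) and (2.9), every time interval $I$ with $|I|\le2$ satisfies
$$\int_I\Big(\delta+\mathcal R+\int_\Omega(Q+N)\,dx\Big)dt\le C\big(|I|^{1/2}+\varepsilon^{1/2}\big).\tag{2.11}$$

## 3. The weak formulation and the wall

We use the bilinear notation
$$(f,Y)=\int_\Omega\langle fY\rangle dx,\qquad\mathcal B(Y)=\int_{\partial\Omega}\langle\gamma f\,Y\,v\cdot n\rangle dS.$$
For $U=(p,u,\theta)$, put $Y_U=p+u\cdot v+\theta\eta$.

**Lemma 5.** *Let $Y(t,x,v)$ be $C^1$ in $(t,x)$ up to the boundary, with $|Y|+\varepsilon^3|\nabla_{t,x}Y|\le W$. Then*
$$(f,Y)\Big|_{t_1}^{t_2}=\frac1\varepsilon\int_{t_1}^{t_2}\Big\{(f,\varepsilon\partial_tY+v\cdot\nabla Y)+\int_\Omega\langle\!\langle\tilde qY\rangle\!\rangle dx-\mathcal B(Y)\Big\}dt+O\Big(\varepsilon+\int_{t_1}^{t_2}\mathcal R\,dt\Big).$$

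*Proof.* The function $f$ is bounded and the right side of (2.2) is integrable. By approximation, Green's formula therefore applies to $Y\mathbf 1_{W\le\varepsilon^{-1/2}}$. The contributions of $r_1$ and $r_2$ are $O(\int\mathcal R)$, by (2.10) and $|r_2|\le\varepsilon^2q^2$.

In the remaining terms, $f$, $\gamma f$ and $\tilde q$ are bounded by $C\varepsilon^{-2}$. Any weight has integral $O(\varepsilon^k)$ over $\{W>\varepsilon^{-1/2}\}$, for every $k$. So the cutoff can be removed within the stated error. ∎

**Lemma 6.** *(i) If $\alpha>0$, $|\Xi|\le W$ and $\langle\Xi\,v\cdot n\rangle=0$ on $\partial\Omega$, then $|\mathcal B(\Xi)|\le C\sqrt{\varepsilon/\alpha}\,\delta$.*

*(ii) If $|U|\le C$ and $u\cdot n=0$ on $\partial\Omega$, then*
$$\varepsilon^{-1}\mathcal B(Y_U)=\frac\alpha\varepsilon\mathcal B(X_U)+O(\mathcal R),\qquad X_U=\mathbf 1_{v\cdot n>0}\big(u\cdot v+\theta(\eta+\tfrac12)\big).$$
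*Moreover $\langle X_U\,v\cdot n\rangle=0$.*

*Proof.* We have $|\beta(z)-\beta(m)|\le C|\sqrt z-\sqrt m|$, and $\gamma_-G$ lies between $m$ and $\gamma_+G\circ R$. Therefore
$$\|\gamma f-\beta(m)/\varepsilon\|_{L^2(d\varsigma)}\le C\sqrt{\varepsilon/\alpha}\,\delta .$$
Subtracting $\beta(m)/\varepsilon$ from $\gamma f$ does not change $\mathcal B(\Xi)$. This proves (i).

Since $\beta'$ and $z\beta''$ are bounded, the oscillation of $\beta'$ between $z$ and $m$ is at most $C|z-m|/(z+m)$. The mean value theorem gives
$$|\beta((1-\alpha)z+\alpha m)-(1-\alpha)\beta(z)-\alpha\beta(m)|\le C\alpha(\sqrt z-\sqrt m)^2,$$
$$|\beta(z)-\beta(m)-\beta'(m)(z-m)|\le C(\sqrt z-\sqrt m)^2 .$$
Take $z=\gamma_+G$, and average the second inequality using $\bar z=m$. We obtain
$$\gamma_-f=(1-\alpha)\gamma_+f\circ R+\alpha\overline{\gamma_+f}+r,\qquad\int_{\Sigma_-}|r|\,d\varsigma\le C\varepsilon^2\delta^2,\qquad|r|\le2/\varepsilon .$$
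Splitting at $\sigma=\varepsilon^{-1/2}$ shows that $\varepsilon^{-1}\int\sigma|r|\,d\varsigma\le C\mathcal R$. Since $Y_U\circ R=Y_U$,
$$\mathcal B(Y_U)=\alpha\int_{\Sigma_+}\gamma_+f\,(Y_U-\overline{Y_U})\,d\varsigma-\int_{\Sigma_-}rY_U\,d\varsigma .$$
Finally $\bar\eta=-1/2$, so $Y_U-\overline{Y_U}=X_U$ on $\Sigma_+$. ∎

Let $d(x)=\operatorname{dist}(x,\partial\Omega)$, and let $x_\partial$ be the nearest boundary point. Fix a smooth cutoff $\phi=\phi(d)\in[0,1]$ that equals $1$ near $\partial\Omega$ and is supported in a collar where $d$ and $x_\partial$ are smooth. In the collar we put $n=n(x_\partial)=-\nabla d$.

The next proof uses a multiplier in the spirit of the moment lemmas of Lions and Perthame [LP].

**Lemma 7 (no concentration at the wall).** *For $\ell>0$ and $|I|\le2$,*
$$\int_I\!\int_\Omega e^{-d/\ell}N\,dx\,dt\le C\ell\big(|I|^{1/2}+\varepsilon^{1/2}\big)+C\varepsilon .$$

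*Proof.* Renormalize with $\beta^2$. Then $(\varepsilon\partial_t+v\cdot\nabla)f^2$ equals $2f$ times the right side of (2.2). By (2.9), (2.10) and $|f|\le1/\varepsilon$,
$$\int_\Omega\big\langle|(\varepsilon\partial_t+v\cdot\nabla)f^2|\big\rangle dx\le C\int_\Omega\big(QN^{1/2}+QJ^{1/2}+\varepsilon Q^2\big)dx\le C(\delta+\sqrt\varepsilon\,\delta^2).\tag{3.1}$$
Test this equation with $Y=\phi\,(1-e^{-d/\ell})\,v\cdot\nabla d/\sigma$. This function is bounded by $1$ and vanishes on $\partial\Omega$. Uniformly in $\ell$,
$$v\cdot\nabla Y=\ell^{-1}\phi\,e^{-d/\ell}\varpi_{n}+O(1).$$
Using (2.1), we get
$$\int_I\!\int_\Omega\phi\,e^{-d/\ell}\langle\varpi_nf^2\rangle\le C\ell\big(|I|^{1/2}+\varepsilon^{1/2}\big).$$
Now apply Lemma 4 with $\mathbf e=n$. For the remaining part, use $(1-\phi)e^{-d/\ell}\le C\ell$ and (2.11). ∎

The following lemma replaces the Knudsen layer.

**Lemma 8.** *On $\partial\Omega\times\mathbb R^D$, let $\Xi=\Xi_0+\mathbf 1_{v\cdot n>0}\Xi_1$. Assume that:*

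* *$\Xi_0$ is $C^1$ in $x$, with $|\Xi_0|+|\nabla_x\Xi_0|\le W$;*
* *$\Xi_1$ is a polynomial in $v$ with smooth coefficients;*
* *$(v\cdot n)\Xi\perp\mathcal N$ at every boundary point.*

*Then, for $\varepsilon\le\alpha$ and $|I|\le\tau$,*
$$\Big|\int_Ie^{-i\lambda t/\varepsilon}\mathcal B(\Xi)\,dt\Big|\le C\sqrt{\varepsilon\tau}.$$

*Proof.* Let $\Theta$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put $\Xi^\varepsilon=\Xi_0+\Theta(v\cdot n/\varepsilon)\Xi_1$. Extend $\Xi$ and $\Xi^\varepsilon$ to the collar, constant along normals. Then
$$\langle|\Xi^\varepsilon-\Xi|\,|v\cdot n|\rangle\le C\varepsilon^2.\tag{3.2}$$
In particular $\mathcal B(\Xi^\varepsilon-\Xi)=O(\varepsilon)$.

Apply Lemma 5 to $Y=e^{-i\lambda t/\varepsilon}\phi\,e^{-d/\varepsilon}\Xi^\varepsilon$, and multiply by $\varepsilon$. The endpoint and error terms are $O(\varepsilon)$. The collision term is at most
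$$C\int_I\!\int_\Omega e^{-d/\varepsilon}Q\le C\sqrt{\varepsilon\tau}.$$
Apart from the oscillating factor, $(\varepsilon\partial_t+v\cdot\nabla)Y$ consists of three kinds of terms.

1. The normal derivative $\varepsilon^{-1}\phi\,e^{-d/\varepsilon}(v\cdot n)\Xi^\varepsilon$. By (3.2) and $|f|\le1/\varepsilon$, replacing $\Xi^\varepsilon$ by $\Xi$ costs $O(\varepsilon)$. By (2.4) and Lemma 7, the rest contributes at most
$$C\int_I\!\int_\Omega e^{-d/\varepsilon}(Q+N)\le C\sqrt{\varepsilon\tau}+C\varepsilon.$$

2. The term containing $\Theta'$. Its $L^2(M\,dv)$ norm is at most $C\varepsilon^{-1/2}e^{-d/\varepsilon}$. By Lemma 7, it contributes at most
$$C\varepsilon^{-1/2}(\varepsilon\tau)^{1/2}\Big(\int_I\!\int_\Omega e^{-d/\varepsilon}N\Big)^{1/2}\le C\sqrt{\varepsilon\tau}.$$

3. Terms bounded by $We^{-d/\varepsilon}$. By (2.1), they contribute $O(\tau\sqrt\varepsilon)$.

Since $\varepsilon\le\tau\le2$, the lemma follows. ∎

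## 4. Proofs of Theorems 3 and 2

For $U=(p,u,\theta)$, set
$$\mathcal AU=\big(c^2\operatorname{div}u,\ \nabla p,\ \tfrac2D\operatorname{div}u\big),\qquad Z_U=\hat A:\nabla u+\hat B\cdot\nabla\theta,$$
$$\mathcal SU=\big(c^2\kappa\Delta\theta,\ \nu\Delta u+\nu(1-\tfrac2D)\nabla\operatorname{div}u,\ c^2\kappa\Delta\theta\big).$$
A direct calculation using (1.1) and parity gives
$$v\cdot\nabla Y_U=Y_{\mathcal AU}+LZ_U,\qquad P(v\cdot\nabla Z_U)=Y_{\mathcal SU}.\tag{4.1}$$
For $\psi\in E_\lambda$, put
$$U^0_\psi=(\psi,u^0,\theta^0)=\Big(\psi,\ \frac{\nabla\psi}{i\lambda},\ \frac{2\psi}{D+2}\Big).$$
Then $Y_{U^0_\psi}=Y_\psi$ and $\mathcal AU_\psi^0=i\lambda U^0_\psi$.

### Proof of Theorem 3

Normalize $\|\psi\|_{L^2}=1$. Recall that $\sqrt\varepsilon\le\tau\le2$.

**Step 1: bounds on $\Lambda$.** By (1.4), $z_u$ and $z_\theta$ have arguments in $[0,\pi/4]$ and moduli comparable to $1/\tau$. Hence $\|\Lambda\|\le C/\tau$.

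As observed in [JM], the trace map is injective on $E_\lambda$. Indeed, if $\psi=\partial_n\psi=0$ on $\partial\Omega$, then the zero extension of $\psi$ is a compactly supported solution of the Helmholtz equation in $\mathbb R^D$, so it vanishes.

Take $\varphi$ to be the complex conjugate of $\psi$ in (1.5). Since $E_\lambda$ is finite dimensional, we get $\operatorname{Re}\Lambda\ge c_1/\tau$. Thus $\|e^{-t\Lambda}\|\le e^{-c_1t/\tau}$.

**Step 2: the viscous layer.** Put
$$k_u=e^{i\pi/4}\sqrt{\frac\lambda{\nu\varepsilon}},\qquad k_\theta=e^{i\pi/4}\sqrt{\frac\lambda{\kappa\varepsilon}},\qquad\mathbf t=\phi\,u^0(x_\partial),\qquad\vartheta=\phi\,\theta^0(x_\partial).$$
Note that $\mathbf t\cdot\nabla d=0$. Define $U^b=(0,u^b,\theta^b)$ by
$$\theta^b=-\frac{z_\theta}{\kappa k_\theta}\vartheta e^{-k_\theta d},\qquad u^b=-\frac{z_u}{\nu k_u}\mathbf te^{-k_ud}+\varepsilon\Big(\frac{z_u}{i\lambda}(\operatorname{div}\mathbf t)e^{-k_ud}+z_\theta\vartheta e^{-k_\theta d}\Big)n .$$
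Let $\ell^{-1}=\min(\operatorname{Re}k_u,\operatorname{Re}k_\theta)$, so that $\ell$ is a constant times $\sqrt\varepsilon$. Let $\mathsf h=\tau^{-1}e^{-d/\ell}$. Using $\nu k_u^2=\kappa k_\theta^2=i\lambda/\varepsilon$, we find
$$\operatorname{div}u^b=-i\lambda\theta^b+O(\varepsilon\mathsf h),\qquad\nabla\operatorname{div}u^b=O(\mathsf h),$$
$$\nu\Delta u^b=\frac{i\lambda}\varepsilon u^b+O(\mathsf h),\qquad\kappa\Delta\theta^b=\frac{i\lambda}\varepsilon\theta^b+O(\mathsf h).$$
Since $c^2-2/D=1$, these relations give
$$\big(\varepsilon^{-1}(\mathcal A-i\lambda)+\mathcal S\big)U^b=O(\mathsf h).$$
On $\partial\Omega$ we have $u^b\cdot n=\varepsilon j$, where
$$j=-\frac{z_u}{\lambda^2}\Delta_{\partial\Omega}\psi+\frac{2z_\theta}{D+2}\psi .$$

**Step 3: the interior corrector.** By Green's formula, (1.5) is exactly the Fredholm solvability condition for
$$(c^2\Delta+\lambda^2)\Phi=-2\Lambda\psi\ \text{ in }\Omega,\qquad\partial_n\Phi=-j\ \text{ on }\partial\Omega .$$
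Take the solution orthogonal to $E_\lambda$. It is smooth and linear in $(z_u,z_\theta)$. Put
$$p^1=i\lambda\Phi-\frac{\Lambda\psi}{i\lambda},\qquad U^1=\Big(p^1,\ \nabla\Phi,\ \frac{2p^1}{D+2}\Big).$$
Then $\|U^1\|_{C^2}\le C/\tau$ and $(\mathcal A-i\lambda)U^1=-U^0_{\Lambda\psi}$.

The sum $U=(p,u,\theta)=U^0_\psi+U^b+\varepsilon U^1$ satisfies $u\cdot n=0$ on $\partial\Omega$, and
$$\big(\varepsilon^{-1}(\mathcal A-i\lambda)+\mathcal S\big)U=-U^0_{\Lambda\psi}+O(1+\mathsf h),\tag{4.2}$$
$$|U-U^0_\psi|\le C\sqrt\varepsilon(1+\mathsf h),\qquad|\nabla U|\le C(1+\mathsf h),\qquad\varepsilon|\nabla^2U|\le C.\tag{4.3}$$

Put $Y=Y_U+\varepsilon Z_U$. We apply Lemma 5 to $e^{-i\lambda t/\varepsilon}Y$ on an interval $I=[t_1,t_2]$ with $|I|\le\tau$. Since $\|\mathsf h\|_{L^2}\le C\varepsilon^{1/4}/\tau$, (4.3) gives
$$|(f,Y-Y_\psi)|\le C\varepsilon^{1/4}\le C\sqrt\tau.\tag{4.4}$$

**Step 4: interior terms.** By (2.3),
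$$\varepsilon^{-1}\langle\!\langle\tilde qY\rangle\!\rangle=\langle\!\langle\tilde qZ_U\rangle\!\rangle=-\varepsilon^{-1}\langle fLZ_U\rangle+\langle\!\langle\mathfrak nZ_U\rangle\!\rangle .$$
By (4.1) and (4.2), the interior terms in Lemma 5 equal $e^{-i\lambda t/\varepsilon}$ times
$$-(f,Y_{\Lambda\psi})+O\big(1+\|\mathsf h\|_{L^2}\big)+\big(f,P^\perp(v\cdot\nabla Z_U)\big)+\int_\Omega\langle\!\langle\mathfrak nZ_U\rangle\!\rangle dx .$$
The second term has integral $O(\tau+\varepsilon^{1/4})$ over $I$. By (2.3), (2.4) and (4.3), the last two terms are bounded by $C\int_\Omega(Q+N+\mathsf hN)\,dx$. Lemma 7 gives
$$\int_I\!\int_\Omega\mathsf hN\le\frac C\tau\big(\sqrt{\varepsilon\tau}+\varepsilon\big)\le C\sqrt\tau .$$
With (2.11), all terms except the first therefore contribute $O(\sqrt\tau)$.

**Step 5: boundary terms.** By Lemma 6(ii),
$$\varepsilon^{-1}\mathcal B(Y)=\mathcal B\Big(\frac\alpha\varepsilon X_U+Z_U\Big)+O(\mathcal R).$$
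The definitions (1.4) are equivalent to
$$\frac\alpha\varepsilon\Big(1-\frac{z_u}{\nu k_u}\Big)=\sqrt{2\pi}\,z_u,\qquad\frac\alpha\varepsilon\Big(1-\frac{z_\theta}{\kappa k_\theta}\Big)=\sqrt{2\pi}\,\frac{D+2}{D+1}z_\theta .$$
On $\partial\Omega$ we also have $\nabla u=-\frac{z_u}\nu n\otimes u^0+O(1)$ and $\nabla\theta=-\frac{z_\theta}\kappa\theta^0n+O(1)$. Consequently
$$\frac\alpha\varepsilon X_U+Z_U=z_u\Xi_u+z_\theta\Xi_\theta+\Xi_r,$$
where
$$\Xi_u=\sqrt{2\pi}\,\mathbf 1_{v\cdot n>0}\,u^0\cdot v-\nu^{-1}\hat A:n\otimes u^0,$$
$$\Xi_\theta=\theta^0\Big(\sqrt{2\pi}\,\tfrac{D+2}{D+1}\,\mathbf 1_{v\cdot n>0}\,(\eta+\tfrac12)-\kappa^{-1}\hat B\cdot n\Big).$$
The remainder satisfies $|\Xi_r|\le(1+\alpha/\tau)W$. It also satisfies $\langle\Xi_r\,v\cdot n\rangle=0$, because all the other terms do. By Lemma 6(i),
$$|\mathcal B(\Xi_r)|\le C\big(\sqrt{\varepsilon/\alpha}+\sqrt{\varepsilon\alpha}/\tau\big)\delta\le C\delta .$$

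We now check the orthogonality needed for Lemma 8. For a tangent vector $\mathbf s$,
$$\overline{(u^0\cdot v)(\mathbf s\cdot v)}=u^0\cdot\mathbf s,\qquad\overline{\eta+\tfrac12}=0,\qquad\overline{(\eta+\tfrac12)^2}=\tfrac{D+1}2 .$$
Together with (1.1) and parity, these identities show that $(v\cdot n)\Xi_u\perp\mathcal N$. They also show that $(v\cdot n)\Xi_\theta$ is orthogonal to $1$, $\mathbf s\cdot v$ and $\eta$. Put $p_*(x)=\langle(v\cdot n)^2\Xi_\theta\rangle$. Then $(v\cdot n)(\Xi_\theta-p_*)\perp\mathcal N$.

Lemma 6(ii), applied to $(p_*,0,0)$, gives $z_\theta\mathcal B(p_*)=O(\mathcal R)$. Lemma 8 applies to $\Xi_u$ and to $\Xi_\theta-p_*$. Hence
$$\Big|\int_Ie^{-i\lambda t/\varepsilon}\varepsilon^{-1}\mathcal B(Y)\,dt\Big|\le C\frac{\sqrt{\varepsilon\tau}}\tau+C\sqrt\tau\le C\sqrt\tau .$$

**Step 6: iteration.** Define the linear form $F(t)\psi=e^{-i\lambda t/\varepsilon}(f(t),Y_\psi)$ on $E_\lambda$. Steps 4 and 5 and (4.4) give
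$$\Big\|F(t_2)-F(t_1)+\int_{t_1}^{t_2}F(t)\Lambda\,dt\Big\|\le C\sqrt\tau\qquad(0\le t_2-t_1\le\tau).$$
Since $\|\Lambda\|\le C/\tau$, Gronwall's lemma yields
$$\|F(t_2)-F(t_1)e^{-(t_2-t_1)\Lambda}\|\le C\sqrt\tau$$
on the same intervals. Divide $[0,t]$ into intervals of length $\tau$, starting from $t$, and one shorter interval. By Step 1,
$$\|F(t)-F(0)e^{-t\Lambda}\|\le C\sqrt\tau\sum_{k\ge0}e^{-c_1k}\le C\sqrt\tau .$$
By (2.8), we may replace $f$ by $g_\varepsilon$. ∎

### Proof of Theorem 2

Apply Lemma 5 to $e^{-i\lambda t/\varepsilon}Y_\psi$. By (4.1) and (2.4), the interior term is bounded by $C\int_\Omega(Q+N)\,dx$. By Lemma 6, the boundary term is bounded by $C\sqrt{\alpha/\varepsilon}\,\delta+C\mathcal R$. This bound also holds when $\alpha=0$.

Since $\alpha/\varepsilon$ is bounded, (2.8) and (2.11) give
$$|e^{-i\lambda t/\varepsilon}\mathfrak a_\varepsilon(t;\psi)-\mathfrak a_\varepsilon(0;\psi)|\le C(\sqrt t+\sqrt\varepsilon)\qquad(0\le t\le2).$$
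So there are $t_0\in(0,T/2)$ and $c_2>0$ such that, for small $\varepsilon$,
$$|\mathfrak a_\varepsilon(t+\pi\varepsilon/\lambda;\psi)-\mathfrak a_\varepsilon(t;\psi)|\ge c_2\qquad(0\le t\le t_0).$$
Translations are equicontinuous along any convergent sequence in $L^1(0,T)$. Hence no subsequence of $\mathfrak a_\varepsilon(\cdot\,;\psi)$ converges in $L^1(0,T)$, and no subsequence of $g_\varepsilon$ converges strongly. ∎

## 5. Proof of Theorem 1

Now $\tau\to0$, and constants may depend on $T$. Extract a subsequence such that $f\rightharpoonup g$ weakly-$*$ in $L^\infty(0,\infty;L^2(M\,dv\,dx))$ and $\tilde q\rightharpoonup q_0$ weakly in $L^2(dt\,dx\,d\mu)$.

By (2.2), (2.10) and (3.1), the functions $(\varepsilon\partial_t+v\cdot\nabla)f^k$, $k=1,2$, are bounded in $L^1(\Omega_{T+1};L^1(M))$. Integrate along characteristics. For $0<s<\min(1,\ell/V)$ we get
$$\int_0^T\!\!\int_{d>\ell}\int_{|v|<V}|f^k(t+\varepsilon s,x+sv,v)-f^k(t,x,v)|\,M\,dv\,dx\,dt\le Cs.\tag{5.1}$$

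**Step 1: $N$ is equi-integrable on $\Omega_T$.** We use the dispersion idea of [GS1]. By Lemma 4, it suffices to treat $\langle f^2\rangle$.

Let $E=\{(t,x)\in\Omega_T:\langle f^2\rangle>K\}$. Each time slice of $E$ has measure at most $C/K$. We split $\int_E\langle f^2\rangle$ into three parts.

The region $d\le\ell$ contributes at most $C(\ell+\varepsilon)$, by Lemma 7. The region $|v|\ge V$ contributes at most $C\|a^{-1}\mathbf 1_{|v|\ge V}\|_5$, by Hölder's inequality and (2.9). By (5.1), the rest is at most
$$Cs+\int_{\Omega_{T+1}}\big\langle f^2\,\mathbf 1_E(t-\varepsilon s,x-sv)\big\rangle\,dx\,dt\le Cs+C(Ks^D)^{-1/5}.$$
For the last inequality, note that the velocities concerned form a set of Lebesgue measure at most $C/(Ks^D)$, and that $a^{-4}M$ is bounded.

Let $\varepsilon\to0$, then $K\to\infty$, then $s\to0$, and finally $\ell\to0$ and $V\to\infty$. This proves the claim.

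**Step 2: the defects vanish.** Chebyshev's inequality gives $\|\mathbf 1_{G>3/2}\|_1\le C\min(1,\varepsilon^2N)^{5/4}$. By Step 1,
$$\varepsilon^{-2}\|\mathbf 1_{G>3/2}\|_{9/8}\le CN\min(1,\varepsilon^2N)^{1/9}\to0\quad\text{in }L^1(\Omega_T).\tag{5.2}$$
Let $w(v)\ge0$ be locally bounded with $w=o(|v|^2)$. We claim that
$$\varepsilon^{-2}\langle wG\mathbf 1_{G>3/2}\rangle\to0\quad\text{in }L^1(\Omega_T).\tag{5.3}$$
Large velocities contribute uniformly little, by (2.9). For bounded velocities, the set $\{G>K\}$ contributes $O(1/\log K)$ by (2.1), and the contribution of $\{3/2<G\le K\}$ tends to zero by (5.2). This proves (5.3).

Taking $w=a$, we get $J\to0$ in $L^1(\Omega_T)$, and so $\mathcal R\to0$ in $L^1(0,T)$. Taking $w=(1+|v|)^s$ proves the last assertion of (c).

**Step 3: compactness in space.** Use (2.4) with $\xi=P^\perp(\sigma\operatorname{sgn}P^\perp f)$. This gives
$$\|P^\perp f\|_{L^1(\Omega_T;L^1(\sigma M))}\le C\varepsilon.\tag{5.4}$$
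Thus $g=p+u\cdot v+\theta\eta$ for some functions $p,u,\theta$. Write $Pf=Y_{U_\varepsilon}$. The coefficients $U_\varepsilon$ are bounded in $L^\infty_tL^2_x$, and we extend them by zero outside $\Omega$.

Let $\zeta\in C_c^\infty(\{|v|<V\})$. By (5.1) and (5.4),
$$\langle\zeta Pf\rangle(t,x)=\int\zeta(v)\,Pf(t+\varepsilon s,x+sv,v)\,M\,dv+O(s+\varepsilon)$$
in $L^1((0,T)\times\{d>\ell\})$. The integral is a spatial convolution of $U_\varepsilon(t+\varepsilon s)$ with a smooth kernel depending only on $s$ and $\zeta$. For fixed $s$, it is therefore Lipschitz in $x$, uniformly in $t$ and $\varepsilon$.

Finitely many such $\zeta$ determine an element of $\mathcal N$. The strip $d\le\ell$ contributes $O(\sqrt\ell)$ to the $L^1$ norm of $U_\varepsilon$. Hence, for spatial mollifiers $\chi_h$,
$$\lim_{h\to0}\limsup_{\varepsilon\to0}\|U_\varepsilon-\chi_h*U_\varepsilon\|_{L^1(\Omega_T)}=0.\tag{5.5}$$

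**Step 4: compactness in time.** We claim that $(f,Y)\to(g,Y)$ in $L^2(0,T)$ for every $Y\in L^2(\Omega;\mathcal N)$. It suffices to consider the following three families. Their span is dense, by the Helmholtz decomposition and the completeness of the Neumann eigenfunctions.

* The real and imaginary parts of $Y_\psi$, for all modes $\psi$. Here $(f,Y)\to0$ in $L^2(0,T)$, by Theorem 3 and (2.8).
* $Y=\mathbf w\cdot v+\vartheta\eta$, with $\mathbf w,\vartheta\in C_c^\infty(\Omega)$ and $\operatorname{div}\mathbf w=0$. Here $v\cdot\nabla Y\perp\mathcal N$. Lemma 5, (2.4) and (2.11) bound the increments of $(f,Y)$ by $C(|t_2-t_1|^{1/2}+\varepsilon^{1/2})$. The Arzelà–Ascoli argument gives uniform convergence to a continuous limit.
* $Y=1$. Lemmas 5 and 6(ii), Step 2, (1.3) and (2.8) give $(f,1)\to0$ uniformly.

This proves the claim. The first family shows that $\int_\Omega p\psi=0$ for all modes, so $p$ does not depend on $x$. The third shows that $\int_\Omega(p-\theta)=0$. Thus $p=\theta_\Omega$.

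The claim also implies that $\chi_h*U_\varepsilon$ converges in $L^1(\Omega_T)$ for fixed $h$. By (5.4), (5.5) and (2.8), both $f$ and $g_\varepsilon$ converge to $g$ in $L^1(\Omega_T;L^1(\sigma M))$. They are bounded in $L^\infty_tL^1(\sigma M\,dv\,dx)$, so the convergence holds with every finite time exponent.

By interpolation between $L^1(aM)$ and $L^{5/2}(aM)$, $\|f-g\|_{9/4}\to0$ in measure on $\Omega_T$. Its square is equi-integrable, by Step 1. Hence
$$f\to g\quad\text{in }L^2\big(\Omega_T;L^{9/4}(aM)\big).\tag{5.6}$$
Since $\langle h^2\rangle\le C\|h\|_{9/4}^2$, this proves (a).

**Step 5: the boundary condition.** Apply Lemma 5 to $Y=\varphi(t,x)\xi(v)$, with $\varphi\in C_c^\infty((0,T)\times\mathbb R^D)$ and $|\xi|\le W$, and multiply by $\varepsilon$.

The boundary term is zero if $\varphi$ is supported in $\Omega_T$. If $\langle\xi v\rangle=0$, it tends to zero for every $\varphi$, by Lemma 6(i). In both cases,
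$$-\int_{\Omega_T}\langle g\xi v\rangle\cdot\nabla\varphi=\int_{\Omega_T}\varphi\,\langle\!\langle q_0\xi\rangle\!\rangle.\tag{5.7}$$
Take $\xi=1$, $A_{ij}$ and $B_i$. We find that the zero extensions of $u$ and $\theta$ to $\mathbb R^D$ satisfy
$$\operatorname{div}u=0,\qquad\nabla u+\nabla u^{\mathsf T}\in L^2_{t,x},\qquad\nabla\theta\in L^2_{t,x}.$$
By Korn's inequality on $\mathbb R^D$, the extensions lie in $L^2_tH^1(\mathbb R^D)$. So $u,\theta\in L^2(0,T;H_0^1(\Omega))$. Using (5.7) in the interior and density, we get for almost every $(t,x)$
$$\langle\!\langle q_0\xi\rangle\!\rangle=\langle\xi\,(A:\nabla u+B\cdot\nabla\theta)\rangle\qquad\text{for all }\xi\in L^2(aM).\tag{5.8}$$

**Step 6: the corrector and the equations.** We have
$$|\mathfrak n-(f'f_1'-ff_1)|\le C\varepsilon^{-2}(\mathbf 1_{G>3/2})^\#.$$
By (5.2), (5.6) and $[g]=0$,
$$\mathfrak n\to g'g_1'-gg_1=-\tfrac12[g^2]\quad\text{in }L^1\big(\Omega_T;L^{9/8}(d\mu)\big).$$
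Let $\zeta(t,x,v)$ be measurable with $|\zeta|\le W$, and put $\xi=P^\perp\zeta$. Then $\hat\xi\in L^\infty(\Omega_T;L^9(aM))$. Passing to the limit in (2.4) and using (5.8), we obtain
$$\frac1\varepsilon\int_{\Omega_T}\langle\zeta P^\perp f\rangle\to\int_{\Omega_T}\Big\langle\zeta\Big(\tfrac12P^\perp(g^2)-\hat A:\nabla u-\hat B\cdot\nabla\theta\Big)\Big\rangle .$$
This completes the proof of (c). In particular, weakly in $L^1(\Omega_T)$,
$$\varepsilon^{-1}\langle Af\rangle\rightharpoonup u\otimes u-\tfrac{|u|^2}DI-\nu(\nabla u+\nabla u^{\mathsf T}),\qquad\varepsilon^{-1}\langle Bf\rangle\rightharpoonup\tfrac{D+2}2(u\theta-\kappa\nabla\theta).$$

Finally, apply Lemma 5 to $Y=\mathbf w\cdot v+\vartheta\eta$, with $\mathbf w,\vartheta\in C_c^\infty([0,T)\times\Omega)$ and $\operatorname{div}\mathbf w=0$. By Step 2,
$$(f(0),Y(0))+\int_0^T\Big\{(f,\partial_tY)+\varepsilon^{-1}\big(f,\,A:\nabla\mathbf w+B\cdot\nabla\vartheta\big)\Big\}dt\to0 .$$
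We have $\langle gv\rangle=u$ and $\langle g\eta\rangle=\frac{D+2}2\theta-\theta_\Omega$. By (2.8), the corresponding moments of $f(0)$ converge to $u^{in}$ and $\frac D2\theta^{in}-\rho^{in}$. Inserting the flux limits gives the weak form of the system in (b), with the stated initial data. Weak continuity in time follows from Step 4. ∎
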